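\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Pro]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Embedded minimal surfaces of nonzero degree]{Embedded minimal surfaces of nonzero degree in $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all but finitely many classes in $H_2(\CP^2,\Z)$ contain a closed, connected, embedded minimal surface which is not a complex curve. The surface of degree $k$ has genus $\frac12(k-1)(k-2)+3k^2$, the smallest value compatible with its $\Z_k\times\Z_k$-symmetry, and its area exceeds that of a complex curve of the same degree by a bounded amount. It is obtained by joining three nearly minimal tori to the Fermat curve through small catenoidal necks. The analysis takes place on a quotient of genus three, where the harmonic map equation is a perturbation of size $1/k$ of Laplace's equation.
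\end{abstract}

\maketitle

\section{Introduction}

Complex curves in a K\"ahler surface minimize area in their homology classes, and they are the basic examples of minimal surfaces in codimension two. In $\CP^2$ with the Fubini--Study metric, every nonzero homology class contains a smooth complex curve, suitably oriented. Several classical theorems say that a minimal surface with one further property must be such a curve. Lawson and Simons \cite{LS} proved this for stable surfaces, and Wolfson \cite{Wo} for symplectic ones. This paper concerns the corresponding question for embeddedness: \emph{is a closed, connected, embedded minimal surface of nonzero degree in $\CP^2$ necessarily a complex curve?}

In low genus the answer is yes, by work of Webster \cite{We1,We2}. His formulas for the number of complex tangent planes show that an embedded minimal surface of degree $d$ and genus $g$ either is a complex curve or satisfies
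\begin{equation}\label{eq:websterbound}
g\geq\tfrac12(|d|+1)(|d|+2).
\end{equation}
An embedded minimal sphere is therefore a line or a conic. In genus one and two, an embedded minimal surface is a smooth cubic or is null-homologous, as the Clifford torus is.

To our knowledge, it has remained open whether the second alternative occurs for any $d\neq0$. The twistor construction of Eells and Wood \cite{EW} gives many non-holomorphic minimal surfaces of nonzero degree, but none of them is embedded (Remark~\ref{rem:known}). Minimal Lagrangian surfaces of higher genus have been constructed by Haskins and Kapouleas \cite{HK} and by Heller, Ouyang and Pedit \cite{HOP}. They have degree zero and must intersect themselves. Embedded minimal surfaces of large genus in codimension two have recently been found by Karpukhin, Kusner, McGrath and Stern \cite{KKMS} and by Caniato \cite{Ca}, but these lie in the $4$-sphere, where there is no homology class to prescribe.

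We prove that the second alternative occurs in all but finitely many degrees. The metric is normalized so that a line has area $\pi$, and $\Gamma_k\cong\Z_k\times\Z_k$ denotes the group which multiplies the homogeneous coordinates by $k$-th roots of unity.

\begin{The*}
For every sufficiently large integer $k$, there is a closed, connected, oriented, embedded minimal surface of degree $k$ in $\CP^2$ which is not a complex curve. It is $\Gamma_k$-invariant, and its genus and area are
\[
g=\tfrac12(k-1)(k-2)+3k^2,\qquad \Area=\pi k+\tfrac{4\pi^2}{\sqrt3}+O(k^{-2}).
\]
\end{The*}

Reversing the orientation gives degree $-k$. The least area in the homology class is $\pi k$, so there is no constant $c>1$ such that an embedded minimal surface with less than $c$ times the least area must be holomorphic. The genus cannot be lowered while keeping the symmetry: Theorem~\ref{thm:genus} shows that it is the least genus of a non-holomorphic, $\Gamma_k$-invariant, embedded minimal surface of degree $k$.

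The proof gives no explicit threshold for $k$, and we do not treat the remaining small degrees. We also do not know whether equality can hold in \eqref{eq:websterbound} for $d\ne0$.

\medskip
\noindent
{\bf Overview.}
The Fermat curve $w_0^k+w_1^k+w_2^k=0$ touches the torus
\[
|w_0|=2^{1/k}|w_1|=2^{1/k}|w_2|
\]
in $k^2$ points, and likewise the two tori obtained by permuting the coordinates. The three tori are disjoint. They are close to the Clifford torus, and their small mean curvature pulls them away from the curve. We balance this force by placing a neck of size about $k^{-3}$ at each point of contact. There the two tangent planes share exactly one line, so the necks are not ordinary catenoids. They are modelled on one of the minimal annuli in $\R^4$ found by Hoffman and Osserman \cite{HO}.

We divide by $\Gamma_k$ and treat $t=1/k$ as a real parameter. This technique was applied to Fermat curves in \cite{HOP}, and earlier to Lawson surfaces in \cite{HHT}, in both cases through loop groups. Here it can be used directly on the harmonic map equation, written in logarithmic coordinates (Section~\ref{sec:equations}). The quotient of our configuration is a line with three tori attached. In Section~\ref{sec:nodes} we open its nodes, as in Traizet's method \cite{Tr}, and invert the Laplacian on the resulting surfaces of genus three.

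In Section~\ref{sec:solve} we find a harmonic map for each conformal structure in a three-parameter family, and then choose the parameters so that its Hopf differential vanishes. The size of the necks is fixed by a balancing condition, as in the doubling constructions of Kapouleas and Yang \cite{KY} and of \cite{Ca}. Section~\ref{sec:surfaces} lifts the solution to $\CP^2$ and computes its degree, genus and area. Embeddedness depends on the direction of the force on the necks, and is proved in Section~\ref{sec:embedded}.

\section{The fundamental equations for minimal surfaces in $\CP^2$}\label{sec:equations}

\subsection{Complex and anticomplex points}
Let $f\colon\Sigma\to\CP^2$ be a conformal minimal immersion of degree $d$ of a closed, connected Riemann surface of genus $g$. We regard $T\CP^2$ as a Hermitian vector bundle and write $df=f_z\,dz+f_{\bar z}\,d\bar z$. Conformality means that $f_z$ and $f_{\bar z}$ are Hermitian orthogonal.

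Suppose that $f$ is neither holomorphic nor antiholomorphic. The zeros of $f_{\bar z}$ are the \emph{complex points} of $f$. In a coordinate centered at such a point, $f_{\bar z}=\bar z^{\,j}(e+o(1))$ for some vector $e\neq0$, and $j\geq1$ is the multiplicity of the point. \emph{Anticomplex points} are defined in the same way using $f_z$. Let $N_+$ and $N_-$ be the numbers of complex and anticomplex points, counted with multiplicity. If $f$ is an embedding, Webster's formulas \cite{We1,We2} (see also \cite{Wo}) state that
\begin{equation}\label{eq:webster}
N_++N_-=2g-2-d^2,\qquad N_--N_+=3d .
\end{equation}
They imply \eqref{eq:websterbound}. The existence proof does not use them.

\begin{Rem}\label{rem:known}
A Lagrangian surface has $N_\pm=0$, so it can be embedded only if $g=1$. The surfaces of Eells and Wood are Gauss transforms of plane curves. If the curve has degree $e\geq2$ and class $e^*\geq2$, the Pl\"ucker formulas give $N_++N_-=e+e^*+4g-4>2g-2$, which is incompatible with \eqref{eq:webster}.
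\end{Rem}

\subsection{Logarithmic coordinates}
Let $E=\C^3/\C(1,1,1)$, with its quotient norm, and let $\Lambda\subset E$ be the image of $2\pi i\Z^3$. The map
\[
\Exp(W)=[e^{W_0}:e^{W_1}:e^{W_2}]
\]
identifies $E/\Lambda$ with the complement of the three coordinate lines. For $t>0$ and $W,a,b\in E$ put
\[
p_j=\frac{e^{2t\Re W_j}}{\sum_l e^{2t\Re W_l}},\qquad a_j^\circ=a_j-\sum_l p_la_l,
\]
and
\[
h_W(a,b)=\sum_j p_j\,a_j^\circ\,\overline{b_j^\circ},\qquad B_W(a,b)=(a_0^\circ b_0^\circ,\;a_1^\circ b_1^\circ,\;a_2^\circ b_2^\circ)\in E .
\]
Differentiating the K\"ahler potential $\log\sum_j e^{2t\Re W_j}$ twice shows that $W\mapsto\Exp(tW)$ pulls the Fubini--Study metric back to $t^2h_W$. One more derivative gives $\partial_a h_W(b,c)=t\,h_W(B_W(a,b),c)$, so the Christoffel symbols are $tB_W$. Hence a map $\Exp(tW)$ from a Riemann surface is harmonic if and only if
\[
W_{z\bar z}+tB_W(W_z,W_{\bar z})=0 .
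\]
For a conformal metric $e^{2u}|dz|^2$ on the domain we write this as
\begin{equation}\label{eq:harmonic}
\Delta W=\cN(W):=-4t\,e^{-2u}B_W(W_z,W_{\bar z}).
\end{equation}
The equation makes sense for maps into $E/\Lambda$ and for all real $t>0$. The Hopf differential
\begin{equation}\label{eq:hopf}
Q=h_W(W_z,W_{\bar z})\,dz^2
\end{equation}
of a solution is holomorphic, and it vanishes exactly when $\Exp(tW)$ is weakly conformal.

The $p_j$ are bounded Lipschitz functions of $tW$. Therefore
\begin{equation}\label{eq:bounds}
|h_W|+|B_W|\leq C,\qquad |h_W-h_{W'}|+|B_W-B_{W'}|\leq Ct\,|W-W'|
\end{equation}
on all of $E$, with a universal constant $C$.

\subsection{Symmetries}
The maps
\[
R(W)=(W_2,W_0,W_1),\qquad \kappa(W)=(\overline W_0,\overline W_2,\overline W_1)
\]
generate a group $G\cong S_3$. It acts on $E$ and on $E/\Lambda$, and by the same formulas it acts isometrically on $\CP^2$. In particular it preserves \eqref{eq:harmonic}. On $E$ we have
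\begin{equation}\label{eq:sumR}
1+R+R^2=0 .
\end{equation}

We use the basis $n=(1,0,0)$, $v=(0,1,-1)$ of $E$. At a point where $p_1=p_2$, put $p=p_0$. Then $n^\circ=(1-p,-p,-p)$ and $v^\circ=v$, so
\begin{equation}\label{eq:nv}
\begin{gathered}
h(n,n)=p(1-p),\qquad h(v,v)=1-p,\qquad h(n,v)=0,\\
B(n,n)=(1-2p)\,n,\qquad B(v,v)=-n .
\end{gathered}
\end{equation}
For the form $h_0$ at $W=0$ this gives $h_0(n,n)=\frac29$ and $h_0(v,v)=\frac23$.

\section{Opening the nodes}\label{sec:nodes}

\subsection{The nodal configuration}
Let $\ell$ be the line $w_0+w_1+w_2=0$. We call its intersections $q_j$ with the coordinate lines $\{w_j=0\}$ the \emph{punctures}, and we write $L\colon\ell\setminus\{q_0,q_1,q_2\}\to E/\Lambda$ for the inclusion. Near $[-2:1:1]$ we parametrize $\ell$ by $[-2\cos\xi:e^{i\xi}:e^{-i\xi}]$. Then $\kappa$ acts by $\xi\mapsto\bar\xi$, and
\begin{equation}\label{eq:L}
L(\xi)=\bigl(i\pi+\log(2\cos\xi)\bigr)\,n+i\xi\,v,\qquad L'(\xi)=iv-\tan\xi\;n .
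\end{equation}
Fix $r>0$ so small that $\{|\xi|\leq4r\}$ is an embedded disc which contains no puncture and is disjoint from its images under $R$ and $R^2$. Fix a smooth $G$-invariant conformal metric on $\ell$ which equals $|d\xi|^2$ on this disc.

The construction depends on three real parameters $\bx=(\alpha,\lambda,\delta)$, which control the position of the nodes, the shape of the tori and the size of the necks. Put
\begin{equation}\label{eq:params}
\begin{gathered}
\beta(\alpha)=\tfrac49\log(2\cos\alpha),\qquad \sigma=\sqrt3\,\pi\,\bigl(2\beta(\alpha)+\lambda\bigr),\\
s=\sqrt{\tfrac13+t\lambda},\qquad \eps=\delta t^2 .
\end{gathered}
\end{equation}
The central value of the parameters is
\[
\bx_*=\bigl(0,\;\beta(0),\;\sigma_*/\sqrt6\bigr),\qquad \sigma_*=3\sqrt3\,\pi\beta(0)=\tfrac{4\pi}{\sqrt3}\log2>0 .
\]
We let $\bx$ vary in a small closed ball $\mathcal P$ about $\bx_*$ on which $|\alpha|\leq r/2$ and $\sigma,\delta>0$. From now on $t$ is sufficiently small, and all constants $C$ and all $O$-terms are uniform in $t$ and $\bx\in\mathcal P$.

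Let $T$ be the flat torus
\[
T=\C\big/\{\pi(j+isl): j,l\in\Z,\ j+l\text{ even}\},
\]
with coordinate $y$ and area $2\pi^2s$. The real linear map
\begin{equation}\label{eq:A}
A(y)=i\Re(y)\,v+\tfrac is\Im(y)\,n,\qquad A_y=\tfrac12\bigl(iv+\tfrac1s n\bigr),\quad A_{\bar y}=\tfrac12\bigl(iv-\tfrac1sn\bigr),
\end{equation}
induces an isomorphism from $T$ onto the compact torus of purely imaginary elements of $E/\Lambda$. It satisfies $\kappa A(y)=A(\bar y)$. The torus $L(\alpha)+A$ passes through the point $\xi=\alpha$ of $\ell$.

\begin{Lem}\label{lem:torus}
Along $L(\alpha)+A$ we have $p_1=p_2$ and $p=p_0=\frac13+t\beta(\alpha)+O(t^2)$. Moreover,
\[
\cN(L(\alpha)+A)=-3t^2\bigl(2\beta(\alpha)+\lambda\bigr)\,n+O(t^3).
\]
\end{Lem}

\begin{proof}
The real part of the map is the constant $\log(2\cos\alpha)\,n$. Thus $p_1=p_2$ and $p=(2\cos\alpha)^{2t}/((2\cos\alpha)^{2t}+2)$, which has the stated expansion. By \eqref{eq:nv} and \eqref{eq:A},
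\[
\cN(L(\alpha)+A)=-t\bigl(B(iv,iv)-s^{-2}B(n,n)\bigr)=t\,s^{-2}(1-2p-s^2)\,n .
\]
Now insert the expansions of $p$ and $s^2$.
\end{proof}

\subsection{The Riemann surfaces}
Put $z=\xi-\alpha$. The \emph{nodes} are the point $z=0$ of $\ell$, its images under $R$ and $R^2$, and the point $y=0$ of $T$. Let $S_\ell$ be $\ell$ with the disc $\{|z|<\eps\}$ and its two images removed. Let $S_0=T\setminus\{|y|<\eps\}$, and take two further copies $S_j=R^jS_0$. We glue $S_0$ to $S_\ell$ by
\[
zy=\eps^2,
\]
and attach $S_1$ and $S_2$ equivariantly. The result is a closed Riemann surface $S$ of genus three. The group $G$ acts on it, with $\kappa(y)=\bar y$ on $S_0$. We write $\mathring S=S\setminus\{q_0,q_1,q_2\}$.

The \emph{neck} is the annulus $\{|z|\leq r,\ |y|\leq r\}\subset S$, and its \emph{waist} is the circle $|z|=|y|=\eps$. All maps on $S$ will be $G$-equivariant. We therefore give formulas near this neck only, and extend them to the other two by $R$.

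The metrics of $\ell$ and $T$ agree along the waist, so they define a continuous $G$-invariant conformal metric on $S$. We use two weights. The first, $\rho$, is the distance to the nodes, measured in $\ell$ or in $T$. Thus $\rho\geq\eps$ on $S$, and $\rho=\max(|z|,|y|)$ on the neck. The second, $\mu$, is the distance to the punctures on $\ell$, and equals $1$ on the tori. We also fix a smooth cutoff function $\chi$ with $\chi=1$ on $[0,r]$ and $\chi=0$ on $[2r,\infty)$.

\subsection{The Green operator}
Let $\mathcal X$ be the Banach space of measurable $G$-equivariant maps $\varphi\colon S\to E$ for which
\[
\|\varphi\|=\operatorname*{ess\,sup}\ (\rho\mu)^{3/2}|\varphi|
\]
is finite. Such maps are integrable, and we define the \emph{flux} of $\varphi$ by
\[
m=m(\varphi)=-\frac1{2\pi}\int_{S_0}\varphi .
\]
It satisfies $\kappa m=m$ and $|m|\leq C\|\varphi\|$.

\begin{Lem}\label{lem:green}
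For $\varphi\in\mathcal X$ there is a unique continuous $G$-equivariant map $V=\cG\varphi\colon S\to E$ with $\Delta V=\varphi$ in the sense of distributions. It is $C^1$ on $\mathring S$, and the following estimates hold.
\begin{enumerate}[(i)]
\item On $\mathring S$ we have $|V|\leq C|\log t|\,\|\varphi\|$ and $|dV|\leq C\rho^{-1}\mu^{-1/2}\|\varphi\|$.
\item On the neck we have $|d(V+m\log|z|)|\leq C\rho^{-1/2}\|\varphi\|$.
\item There is a harmonic function $H\colon\{|z|<2r\}\to E$ such that, along $|z|=r$,
\[
|d(V+m\log|z|-H)|\leq C\bigl(\|\varphi\mathbf 1_{S_\ell}\|+t^3\|\varphi\|\bigr).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
The difference of two solutions is a constant fixed by $R$, so it is zero by \eqref{eq:sumR}. For existence we solve the equation on $\ell$ and on $T$, and then match the solutions.

Let $\mathsf g_\ell$ and $\mathsf g_T$ be the Green functions of mean zero, with singularity $\frac1{2\pi}\log(\mathrm{dist})$. Let $P_\ell$ and $P_T$ be the Green potentials of $\varphi|_{S_\ell}$ and $\varphi|_{S_0}$, extended by zero to $\ell$ and $T$. The gradients of the Green functions are bounded by $C/\mathrm{dist}$, and
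\[
\int_{\C}|x-x'|^{-1}|x'|^{-3/2}\,d^2x'=C|x|^{-1/2}.
\]
Hence $P_\ell$ is continuous and satisfies
\begin{equation}\label{eq:potential}
|P_\ell|+(\rho\mu)^{1/2}|dP_\ell|\leq C\|\varphi\mathbf 1_{S_\ell}\|,
\end{equation}
and the same bound holds for $P_T$ with $\|\varphi\|$ on the right. Denote the node $z=0$ by $o$, and set
\[
U_\ell=P_\ell-2\pi\sum_{j=0}^2\mathsf g_\ell(\cdot,R^jo)\,R^jm,\qquad U_T=P_T+2\pi\,\mathsf g_T(\cdot,0)\,m+c_T,
\]
with a constant $c_T$ to be chosen. The total source is zero on $\ell$ by \eqref{eq:sumR}, and on $T$ by the definition of $m$. Therefore $\Delta U_\ell=\varphi$ on $S_\ell$ and $\Delta U_T=\varphi$ on $S_0$.

On the discs of radius $2r$ about the nodes, write
\[
U_\ell=-m\log|z|+a(z),\qquad U_T=m\log|y|+b(y).
\]
The functions $a$ and $b$ are $C^1$, because the sources are bounded near the nodes. They satisfy $|da|\leq C|z|^{-1/2}\|\varphi\|$ and $|db|\leq C|y|^{-1/2}\|\varphi\|$. They are harmonic on the removed discs, so the maximum principle gives
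\begin{equation}\label{eq:inside}
|da|,\ |db|\leq C\eps^{-1/2}\|\varphi\|\qquad\text{on }\{|z|\leq\eps\}\text{ and }\{|y|\leq\eps\},\text{ respectively.}
\end{equation}
Choose $c_T$ so that $b(0)+m\log\eps^2=a(0)$. Then $\kappa c_T=c_T$ and $|c_T|\leq C|\log t|\,\|\varphi\|$. Define
\[
\tilde\cG\varphi=
\begin{cases}
U_\ell+\chi(|z|)\,(b(y)-b(0))&\text{on }S_\ell,\\
U_T+\chi(|y|)\,(a(z)-a(0))&\text{on }S_0 .
\end{cases}
\]
On the neck both expressions equal $-m\log|z|+a(z)+b(y)-b(0)$. So $\tilde\cG\varphi$ is equivariant, is $C^1$ on $\mathring S$, and has Laplacian $\varphi$ on the neck.

By \eqref{eq:inside}, the terms containing $\chi$ are bounded by $C\eps^{3/2}\rho^{-1}\|\varphi\|$, and their gradients are bounded by
\[
C\eps^{3/2}\rho^{-2}\|\varphi\|\leq C\rho^{-1/2}\|\varphi\| .
\]
Together with \eqref{eq:potential}, this proves (i)--(iii) for $\tilde\cG\varphi$, with $H=a-P_\ell$.

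Finally, $\Delta\tilde\cG\varphi=\varphi+\mathcal E\varphi$, where $\mathcal E\varphi$ is supported where the cutoffs vary. The same bounds show that the linear operator $\mathcal E$ has norm at most $C\eps^{3/2}\leq Ct^3$ on $\mathcal X$. The integral of $\mathcal E\varphi$ over $S_0$ is, up to sign, the integral of the normal derivative of $a$ over $|z|=\eps$. This vanishes because $a$ is harmonic inside that circle. Thus $\tilde\varphi=(1+\mathcal E)^{-1}\varphi$ has the same flux as $\varphi$, and $\|\tilde\varphi-\varphi\|\leq Ct^3\|\varphi\|$. The map $\cG\varphi=\tilde\cG\tilde\varphi$ has all the required properties.
\end{proof}

\section{Construction of conformal harmonic maps}\label{sec:solve}

\subsection{The initial map}
Let $\hat W$ be the model map, equal to $L$ on $S_\ell$ and to $L(\alpha)+A$ on $S_0$. It is discontinuous along the waist. We replace it by
\[
W^0=
\begin{cases}
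L+\chi(|z|)\,A(y)&\text{on }S_\ell,\\
L(\alpha)+A(y)+\chi(|y|)\,\bigl(L(\alpha+z)-L(\alpha)\bigr)&\text{on }S_0 .
\end{cases}
\]
On the neck both expressions equal $L(\alpha+z)+A(y)$. Hence $W^0\colon\mathring S\to E/\Lambda$ is smooth and equivariant, and $\Delta W^0$ is supported where the cutoffs vary. On each of the four pieces of $S$,
\begin{equation}\label{eq:initial}
|W^0-\hat W|\leq C\frac{\eps^2}\rho\leq Ct^2,\qquad |d(W^0-\hat W)|\leq C\frac{\eps^2}{\rho^2}\leq C\frac{t^2}\rho,\qquad |\Delta W^0|\leq Ct^4 .
\end{equation}

\subsection{The harmonic map equation}
We look for a solution of \eqref{eq:harmonic} of the form $W=W^0+\cG\varphi$.

\begin{Pro}\label{pro:harmonic}
For small $t$ and all $\bx\in\mathcal P$, there is a unique $\varphi\in\mathcal X$ with $\|\varphi\|\leq t^{3/2}$ such that $W=W^0+\cG\varphi$ solves \eqref{eq:harmonic}. The map $W$ is smooth on $\mathring S$. For fixed $t$ it depends continuously on $\bx$ in $C^1_{loc}$. Furthermore,
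\begin{equation}\label{eq:flux}
\|\varphi\|\leq Ct^2,\qquad \|\varphi\mathbf 1_{S_\ell}\|\leq Ct^3,\qquad m(\varphi)=\sigma t^2\,n+O(t^3),
\end{equation}
and the difference $Y=W-\hat W$ satisfies
\begin{equation}\label{eq:Y}
|Y|\leq Ct^2|\log t|,\qquad |dY|\leq Ct^2\rho^{-1}\mu^{-1/2}.
\end{equation}
\end{Pro}

\begin{proof}
Consider maps $W_i=\hat W+Y_i$, $i=1,2$, on one of the pieces, with $|dY_i|\leq M\mu^{-1/2}$ for some $M\geq1$. The map $L$ is holomorphic and $dL$ has simple poles. Hence $|\partial W_i|\leq CM\mu^{-1}$ and $|\bar\partial W_i|\leq CM\mu^{-1/2}$, and \eqref{eq:bounds} gives
\begin{equation}\label{eq:lipschitz}
|\cN(W_1)-\cN(W_2)|\leq CtM\mu^{-1}|d(Y_1-Y_2)|+Ct^2M^2\mu^{-3/2}|Y_1-Y_2| .
\end{equation}

Equation \eqref{eq:harmonic} says that $\varphi$ is a fixed point of
\[
\Phi(\varphi)=\cN(W^0+\cG\varphi)-\Delta W^0 .
\]
This map preserves equivariance. We have $\cN(\hat W)=0$ on $S_\ell$, and $\cN(\hat W)=O(t^2)$ on the tori by Lemma~\ref{lem:torus}. So \eqref{eq:initial} and \eqref{eq:lipschitz}, with $M=C$, yield $\|\Phi(0)\|\leq Ct^2$.

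On the ball $\|\varphi\|\leq t^{3/2}$ we may take $M=Ct^{-1/2}$, by Lemma~\ref{lem:green}(i) and $\rho\geq\delta t^2$. Then \eqref{eq:lipschitz} gives
\[
\|\Phi(\varphi_1)-\Phi(\varphi_2)\|\leq C\bigl(t^{1/2}+t|\log t|\bigr)\|\varphi_1-\varphi_2\| .
\]
For small $t$, the map $\Phi$ is therefore a contraction of this ball, and its fixed point satisfies $\|\varphi\|\leq Ct^2$. This bound, \eqref{eq:initial} and Lemma~\ref{lem:green}(i) prove \eqref{eq:Y}. In a holomorphic chart, $W$ is a $C^1$ solution of a semilinear elliptic system with smooth coefficients, so it is smooth.

Now apply \eqref{eq:lipschitz} with $Y_1=Y$, $Y_2=0$ and $M=C$. We obtain $\|\varphi-\cN(\hat W)\|\leq Ct^3$, which contains the second estimate in \eqref{eq:flux}. By Lemma~\ref{lem:torus} it also gives
\[
m=\frac{2\pi^2s}{2\pi}\cdot3t^2\bigl(2\beta(\alpha)+\lambda\bigr)\,n+O(t^3)=\sigma t^2\,n+O(t^3).
\]

For continuity, fix $t$ and let $\bx_i\to\bx$. Identify the surfaces by equivariant diffeomorphisms which depend smoothly on the parameters and are the identity near the punctures. By interior elliptic estimates, a subsequence of the solutions converges in $C^1_{loc}(\mathring S)$. The corresponding $\varphi_i$ converge pointwise and are dominated by a multiple of $\mu^{-3/2}$. The limit is thus a fixed point of $\Phi$ in the ball $\|\varphi\|\leq t^{3/2}$, and by uniqueness it is the solution for $\bx$.
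\end{proof}

Combining \eqref{eq:flux} with Lemma~\ref{lem:green}(ii), we obtain on the neck the expansion
\begin{equation}\label{eq:neck}
W=c+L(\alpha+z)+A(y)-\sigma t^2\log\frac{|z|}\eps\;n+\Theta,
\end{equation}
where $c\in E$ is the value of $\cG\varphi$ at $z=\eps$, and
\begin{equation}\label{eq:Theta}
|d\Theta|\leq Ct^2\rho^{-1/2},\qquad |\Theta|\leq Ct^2\rho^{1/2}.
\end{equation}
Indeed, replacing $m$ by $\sigma t^2n$ changes the gradient by at most $Ct^3\rho^{-1}\leq Ct^2\rho^{-1/2}$. The bound on $\Theta$ follows by integrating from $z=\eps$, first along the waist and then radially.

\subsection{The Hopf differential}
The Hopf differential $Q$ of $W$ is holomorphic on $\mathring S$. Near a puncture, \eqref{eq:bounds} and \eqref{eq:Y} give $|Q|\leq C\mu^{-3/2}$, so the pole there is at most simple. By equivariance, $R^*Q=Q$ and $\kappa^*Q=\overline Q$. On the neck we expand
\[
Q=\sum_{j\in\Z}Q_j\,z^j\,\frac{dz^2}{z^2}=\sum_{j\in\Z}\eps^{2j}Q_j\,y^{-j}\,\frac{dy^2}{y^2}.
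\]
The coefficients $Q_j$ are real because of the symmetry $\kappa$. Three of them decide whether $Q$ vanishes.

\begin{Lem}\label{lem:three}
Let $t$ be small. Let $Q$ be any $R$-invariant holomorphic quadratic differential on $\mathring S$ with at most simple poles at the punctures. If $Q_1=Q_0=Q_{-2}=0$, then $Q=0$.
\end{Lem}

\begin{proof}
Otherwise there is a sequence of nonzero such differentials for which $t\to0$ and $\bx$ converges. Normalize them so that the maximum of $|Q|$ over the two circles $|z|=r$ and $|y|=r$ is $1$. We apply the maximum principle to three functions:
\begin{itemize}
\item $\sum_j Q_jz^j$ on the neck;
\item $Q/dy^2$ on $T\setminus\{|y|<r\}$;
\item $Q/Q'$ on the complement in $\ell$ of the three discs of radius $r$. Here $Q'$ is a fixed quadratic differential with simple poles at $q_0,q_1,q_2$ and $\xi=0$, and hence without zeros.
\end{itemize}
All three are uniformly bounded. So a subsequence converges, away from the nodes and punctures, to differentials $Q_\ell$ on $\ell$ and $Q_T$ on the limiting torus, which are not both zero. They have at most double poles at the nodes, and $Q_\ell$ has at most simple poles at the punctures. The Laurent coefficients, being integrals over the two circles, pass to the limit.

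Since $Q_0=Q_1=0$ and $Q_\ell$ is $R$-invariant, $Q_\ell$ is holomorphic at all three nodes. It then has at most three simple poles on the sphere, so $Q_\ell=0$. Since $Q_0=0$, the elliptic function $Q_T/dy^2$ has at most one simple pole, so it is constant. This constant is zero because $Q_{-2}=0$, and we have a contradiction.
\end{proof}

\begin{Lem}\label{lem:coefficients}
The Hopf differential of the map in Proposition~\ref{pro:harmonic} satisfies
\begin{align*}
t^{-2}\,Q_1&=\tfrac19\,\sigma\tan\alpha+O(t),\\
t^{-1}\eps^{-4}\,Q_{-2}&=\tfrac12\bigl(\lambda-\beta(\alpha)\bigr)+O(t),\\
t^{-4}\,Q_0&=\tfrac1{18}\,\sigma^2-\tfrac13\,\delta^2\bigl(1+\tfrac1{\sqrt3}\tan\alpha\bigr)+O(t).
\end{align*}
\end{Lem}

\begin{proof}
On the neck $h_W=h_0+O(t)$. We compute each coefficient on a different circle.

First, $Q_1=\frac1{2\pi i}\oint h_W(W_z,W_{\bar z})\,dz$, taken over $|z|=r$. On this circle $W_z=L'(\alpha+z)+O(t^2)$ and $W_{\bar z}=O(t^2)$. More precisely, Lemma~\ref{lem:green}(iii) and \eqref{eq:flux} give
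\[
W_{\bar z}=-\frac{\sigma t^2}{2\bar z}\,n+H_{\bar z}+O(t^3).
\]
The function $h_0(L'(\alpha+z),H_{\bar z})$ is holomorphic on the whole disc $|z|<2r$, so it does not contribute to the integral. By \eqref{eq:L} and \eqref{eq:nv},
\[
Q_1=-\tfrac12\sigma t^2\,h_0(L'(\alpha),n)+O(t^3)=\tfrac19\sigma t^2\tan\alpha+O(t^3).
\]

Next, $\eps^{-4}Q_{-2}$ is the mean of $h_W(W_y,W_{\bar y})$ over $|y|=r$. By \eqref{eq:Y}, \eqref{eq:bounds} and \eqref{eq:nv},
\begin{equation}\label{eq:modulus}
\eps^{-4}Q_{-2}=h_{L(\alpha)}(A_y,A_{\bar y})+O(t^2)=\frac{1-p}{4s^2}\,(s^2-p)+O(t^2).
\end{equation}
Lemma~\ref{lem:torus} turns this into the second formula.

Finally, $Q_0$ is the mean of $h_W(zW_z,\bar zW_{\bar z})$ over the waist. There \eqref{eq:neck} and \eqref{eq:Theta} give
\begin{align*}
zW_z&=zL'(\alpha)-yA_y-\tfrac12\sigma t^2n+O(t^3),\\
\bar zW_{\bar z}&=-\bar yA_{\bar y}-\tfrac12\sigma t^2n+O(t^3).
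\end{align*}
Both are $O(t^2)$. The functions $z$, $y$ and $y^2$ have mean zero, and $zy=\eps^2$. Hence
\[
Q_0=\tfrac14\sigma^2t^4\,h_0(n,n)-\eps^2h_0(L'(\alpha),A_{\bar y})+O(t^5).
\]
Since $h_0(L'(\alpha),A_{\bar y})=\frac13+\frac1{9s}\tan\alpha$, the third formula follows.
\end{proof}

\subsection{The solution}

\begin{Pro}\label{pro:conformal}
For every small $t>0$ there is $\bx(t)\in\mathcal P$ with $|\bx(t)-\bx_*|\leq Ct$ for which $Q=0$.
\end{Pro}

\begin{proof}
The left-hand sides in Lemma~\ref{lem:coefficients} define a continuous map $\mathcal F_t\colon\mathcal P\to\R^3$. The lemma says that $\mathcal F_t=\mathcal F_0+O(t)$, where $\mathcal F_0$ is an explicit smooth map which vanishes at $\bx_*$. The Jacobian matrix of $\mathcal F_0$ at $\bx_*$ with respect to $(\alpha,\lambda,\delta)$ is triangular, with the nonzero diagonal entries
\[
\tfrac19\sigma_*,\qquad\tfrac12,\qquad-\tfrac2{3\sqrt6}\sigma_* .
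\]
After shrinking $\mathcal P$, independently of $t$, we have $|\mathcal F_0(\bx)|\geq|\bx-\bx_*|/C$ on $\mathcal P$, and $\mathcal F_0$ has Brouwer degree $\pm1$ about $0$. For small $t$ the map $\mathcal F_t$ has the same degree. So it has a zero $\bx(t)$, and $|\bx(t)-\bx_*|\leq Ct$. Now apply Lemma~\ref{lem:three}.
\end{proof}

From here on, $W$ denotes the solution for $\bx=\bx(t)$.

\section{New minimal surfaces}\label{sec:surfaces}

\subsection{The limit of the necks}
Put $z=\eps e^{\tau+i\theta}$, so that $y=\eps e^{-\tau-i\theta}$.

\begin{Lem}\label{lem:catenoid}
As $t\to0$, the maps $\eps^{-1}(W-c-L(\alpha))$ converge in $C^1$, on compact subsets of $\R\times(\R/2\pi\Z)$, to the embedding
\[
K(\tau,\theta)=2\cosh\tau\cos\theta\;iv-e^{\tau}\sin\theta\;v-\sqrt3\,e^{-\tau}\sin\theta\;in-\sqrt6\,\tau\;n .
\]
\end{Lem}

\begin{proof}
We have $L'(\alpha)\to iv$, $1/s\to\sqrt3$ and $\sigma/\delta\to\sqrt6$. The convergence therefore follows from \eqref{eq:neck} and \eqref{eq:Theta}. The vectors $v,iv,n,in$ form a real basis of $E$. The coefficient of $n$ determines $\tau$, and the coefficients of $iv$ and $v$ then determine $\cos\theta$ and $\sin\theta$. So $K$ has a smooth left inverse.
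\end{proof}

With respect to $h_0$, the surface $K$ is the Hoffman--Osserman annulus mentioned in the introduction. Its two ends have limiting tangent planes $\C v$ and $\R\,iv\oplus\R\,in$, which share the line $\R\,iv$.

\subsection{Construction}
The map $\underline f=\Exp(W)$ extends continuously to $S$. Indeed, near $q_0$ we can use the coordinate $x=w_0/w_1$ on $\ell$, and with $V=\cG\varphi$ we have
\begin{equation}\label{eq:puncture}
\underline f=\bigl[\,x\,e^{V_0-V_1}:1:-(1+x)\,e^{V_2-V_1}\bigr].
\end{equation}

Now let $t=1/k$. The map $\pi_k[w_0:w_1:w_2]=[w_0^k:w_1^k:w_2^k]$ is the quotient map of $\Gamma_k$, and the local lifts of $\underline f$ through $\pi_k$ are the branches of $\Exp(tW)$. Thus
\[
\mathring\Sigma_k=\{(P,w)\in\mathring S\times\CP^2:\pi_k(w)=\underline f(P)\}
\]
is an unbranched $\Gamma_k$-covering of $\mathring S$. By \eqref{eq:puncture}, its monodromy around $q_j$ multiplies $w_j$ by $e^{2\pi i/k}$. These elements generate $\Gamma_k$, so $\mathring\Sigma_k$ is connected. Adding $k$ points over each puncture gives a closed Riemann surface $\Sigma_k$. Let $f_k(P,w)=w$.

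\begin{The}\label{thm:immersion}
For large $k$, the map $f_k$ extends to a $\Gamma_k$-equivariant conformal minimal immersion $f_k\colon\Sigma_k\to\CP^2$ of degree $k$ which is neither holomorphic nor antiholomorphic. The genus of $\Sigma_k$ is $\frac12(k-1)(k-2)+3k^2$.
\end{The}

\begin{proof}
On $\mathring\Sigma_k$ the map is harmonic and weakly conformal, by Propositions~\ref{pro:harmonic} and~\ref{pro:conformal}. It is therefore an immersion wherever $dW\neq0$. We have $|d\hat W|\geq\mu^{-1}/C$. By \eqref{eq:Y}, there is thus a constant $M$ such that $dW\neq0$ on $\{\rho\geq M\eps\}$. On $\{\rho\leq M\eps\}$ the same holds for large $k$ by Lemma~\ref{lem:catenoid}.

At a point over $q_0$ there is a coordinate $\zeta$ with $\zeta^k=x$, in which
\begin{equation}\label{eq:lift}
f_k=\bigl[\,\zeta\,e^{t(V_0-V_1)}:1:\nu\,(1+\zeta^k)^t\,e^{t(V_2-V_1)}\bigr],\qquad \nu^k=-1 .
\end{equation}
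The $k$ points over $q_0$ correspond to the $k$ values of $\nu$. By Lemma~\ref{lem:green}(i), the gradient of $V$ in the coordinate $\zeta$ is bounded by a multiple of $|\zeta|^{k/2-1}$. So $f_k$ is $C^1$ at $\zeta=0$, and its differential there is complex linear and transverse to $\{w_0=0\}$. A $C^1$ map which is harmonic away from a point is weakly harmonic, and hence smooth. The other punctures follow by symmetry.

The immersion meets the line $\{w_0=0\}$ exactly at these $k$ points, transversally and positively, so its degree is $k$. By \eqref{eq:Y} and \eqref{eq:A}, both $W_y$ and $W_{\bar y}$ are nonzero along $|y|=r$. So $f_k$ is neither holomorphic nor antiholomorphic. Finally, $\mathring S$ has Euler characteristic $-7$, which gives $2-2g=-7k^2+3k$.
\end{proof}

\subsection{Symmetry and genus}
In the presence of the symmetry $\Gamma_k$, the bound \eqref{eq:websterbound} improves to the genus just found.

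\begin{The}\label{thm:genus}
Let $k\geq3$. Let $\Sigma\subset\CP^2$ be a closed, connected, oriented, embedded minimal surface of degree $k$ which is $\Gamma_k$-invariant and is not a complex curve. Then its genus is at least $\frac12(k-1)(k-2)+3k^2$.
\end{The}

\begin{proof}
Let $\gamma\in\Gamma_k$ multiply $w_0$ by $\omega=e^{2\pi i/k}$. It fixes the line $D=\{w_0=0\}$ pointwise and acts by $\omega$ on its normal bundle. At a point $P\in\Sigma\cap D$, the plane $T_P\Sigma$ is invariant under $d\gamma$. Since $k\geq3$, it is either $T_PD$ or $(T_PD)^\perp$. In the first case the isometry $\gamma|_\Sigma$ fixes a point and its tangent plane pointwise. It is then the identity, and $\Sigma=D$, which is excluded.

So $\Sigma$ meets each coordinate line orthogonally. In particular it avoids the three points where two of these lines meet. The positive intersections are complex points, and each coordinate line carries at least $k$ of them.

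Let $f$ be the inclusion of $\Sigma$. At a complex point $P\in D$, choose a holomorphic coordinate $\zeta$ with $f(\omega\zeta)=\gamma f(\zeta)$, and write $f_{\bar\zeta}=\bar\zeta^{\,j}(e+o(1))$ with $e\neq0$. By conformality $e$ is Hermitian orthogonal to $f_\zeta(0)$. Thus $e\in T_PD$, and $d\gamma(e)=e$. Differentiating the equivariance relation gives $\bar\omega^{\,j+1}e=e$, so $j\geq k-1$.

It follows that $N_+\geq3k(k-1)$. By \eqref{eq:webster},
\[
2g-2=k^2+3k+2N_+\geq7k^2-3k .\qedhere
\]
\end{proof}

\subsection{The area}

\begin{The}\label{thm:area}
The immersions $f_k$ satisfy $\Area(f_k)=\pi k+\frac{4\pi^2}{\sqrt3}+O(k^{-2})$.
\end{The}

\begin{proof}
For a conformal map $f$, the area form has density $|f_z|^2+|f_{\bar z}|^2$. The pullback of the K\"ahler form has density $|f_z|^2-|f_{\bar z}|^2$, and for $f_k$ its integral is $\pi k$. The degree $k^2$ of the covering cancels the factor $t^2$ in the metric, so
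\[
\Area(f_k)-\pi k=2\int_S h_W(W_{\bar z},W_{\bar z})\,\tfrac i2\,dz\wedge d\bar z .
\]
By \eqref{eq:Y}, the piece $S_\ell$ contributes $O(t^4|\log t|)$, and each torus contributes
\[
4\pi^2s\;h_{L(\alpha)}(A_{\bar y},A_{\bar y})+O(t^2)=\pi^2s\,(1-p)\Bigl(1+\frac p{s^2}\Bigr)+O(t^2).
\]
Since $Q=0$, equation \eqref{eq:modulus} gives $s^2=p+O(t^2)$. The contribution is therefore $2\pi^2(1-p)\sqrt p+O(t^2)$. This function of $p$ is stationary at $p=\frac13$, where it equals $4\pi^2/(3\sqrt3)$, and $p=\frac13+O(t)$.
\end{proof}

\section{Embeddedness of the minimal surfaces}\label{sec:embedded}

\subsection*{Strategy}
We work with the quotient map $\underline f$. Self-intersections away from the necks are excluded by convergence to the nodal configuration. At the scale of the necks they are excluded by Lemma~\ref{lem:catenoid}. At the scales in between, the surface looks like two planes which cross along a line, and convergence alone says nothing. We separate these two sheets by a function on $\CP^2$ which takes its maximum over $\ell$ at the node. The separation comes from the logarithmic term in \eqref{eq:neck} and uses the inequality $\sigma>0$.

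\subsection{A separating function}
Consider the function
\[
F(W)=\Re W_0-\tfrac12\log\bigl(e^{2\Re W_1}+e^{2\Re W_2}\bigr)
\]
on $E/\Lambda$. It is Lipschitz, it is unchanged by purely imaginary translations, and $F(W+un)=F(W)+u$ for $u\in\R$. Since $|w_1+w_2|^2\leq2(|w_1|^2+|w_2|^2)$, the smooth function $F\circ L$ attains its maximum $\frac12\log2$ at $\xi=0$. Thus
\begin{equation}\label{eq:FL}
\tfrac12\log2-C|\xi|^2\leq F(L(\xi))\leq\tfrac12\log2\qquad\text{for }|\xi|\leq4r .
\end{equation}

\begin{Lem}\label{lem:separate}
There is a constant $M$ with the following property for all small $t$. If $P\in S_\ell$ and $P'\in S_0$ lie on the neck and $\rho(P),\rho(P')\geq M\eps$, then $W(P)\neq W(P')$.
\end{Lem}

\begin{proof}
The term $A(y)$ in \eqref{eq:neck} is purely imaginary, and $\Theta=O(t^2)$. So on the neck
\[
F(W-c)=F(L(\alpha+z))-\sigma t^2\log\frac{|z|}\eps+O(t^2).
\]
At $P$ we have $|z|\geq M\eps$, and \eqref{eq:FL} gives
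\[
F(W(P)-c)\leq\tfrac12\log2-\sigma t^2\log M+Ct^2 .
\]
At $P'$ we have $|z|\leq\eps/M$. By Proposition~\ref{pro:conformal}, $|\alpha+z|\leq Ct$ there. So \eqref{eq:FL} gives
\[
F(W(P')-c)\geq\tfrac12\log2+\sigma t^2\log M-Ct^2 .
\]
The constants do not depend on $M\geq1$, and $\sigma$ has a positive lower bound on $\mathcal P$. The two values therefore differ once $M$ is large.
\end{proof}

\subsection{Proof of embeddedness}

\begin{The}\label{thm:embedded}
The immersion $f_k\colon\Sigma_k\to\CP^2$ is an embedding for all sufficiently large $k$.
\end{The}

\begin{proof}
It is enough to show that $\underline f\colon S\to\CP^2$ is injective. In that case two points of $\Sigma_k$ with the same image lie over the same point of $S$. Over $\mathring S$ they then coincide by the definition of $\mathring\Sigma_k$, and over a puncture they coincide by \eqref{eq:lift}.

Suppose that, for a sequence $t\to0$, there are points $P\neq P'$ of $S$ with $\underline f(P)=\underline f(P')$. We pass to subsequences without comment. By \eqref{eq:Y}, the map $\underline f$ converges uniformly on $S_\ell$ to the inclusion of $\ell$. On $S_j$ it converges uniformly to an injective parametrization of the torus $R^jT_*$, where
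\[
T_*=\{|w_0|=2|w_1|=2|w_2|\}.
\]
The three tori are disjoint. By the equality case of the triangle inequality, $T_*$ meets $\ell$ only at $[-2:1:1]$. So $P$ and $P'$ converge to the same point $P_*$ of the nodal surface $\ell\cup T_*\cup RT_*\cup R^2T_*$. Up to the action of $R$, there are three possibilities.

\medskip
\noindent{\bf Case 1: $P_*$ is neither a node nor a puncture.}
By \eqref{eq:Y}, on a fixed disc about $P_*$ the maps $W$ converge in $C^1$ to an embedding. They are injective on a smaller fixed disc for small $t$, which contradicts $P\neq P'$.

\medskip
\noindent{\bf Case 2: $P_*=q_0$.}
Near $q_0$ we have $V=Y$, so $|V|\leq Ct^2|\log t|$ and $|x|\,|dV|\leq Ct^2$. The first component $x\,e^{V_0-V_1}$ of \eqref{eq:puncture} therefore differs from $x$ by a function whose Lipschitz constant on a fixed disc tends to zero. It is injective on that disc for small $t$, which again contradicts $P\neq P'$.

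\medskip
\noindent{\bf Case 3: $P_*=[-2:1:1]$.}
Both points lie on the neck, and $\eta=\max(\rho(P),\rho(P'))$ tends to zero. By \eqref{eq:neck}, the $E$-valued map $X=W-c-L(\alpha)$ tends to zero on $\{\rho\leq2\eta\}$. So $X(P)=X(P')$ holds in $E$, and not only modulo $\Lambda$. If $\eta/\eps$ is bounded, this contradicts Lemma~\ref{lem:catenoid}.

Suppose then that $\eta/\eps\to\infty$. Let $A_*$ be the map \eqref{eq:A} for $s=1/\sqrt3$. Since $\eps\log(\eta/\eps)=o(\eta)$, the estimates \eqref{eq:neck} and \eqref{eq:Theta} give, on $\{\rho\leq2\eta\}$,
\begin{equation}\label{eq:planes}
X=iz\,v+o(\eta)\quad\text{on }S_\ell,\qquad X=A_*(y)+o(\eta)\quad\text{on }S_0 .
\end{equation}
Both linear terms have $h_0$-norm $\sqrt{2/3}\,\rho$. Hence $\rho(P)$ and $\rho(P')$ are both $\eta+o(\eta)$.

The set $\{\eta/2\leq\rho\leq2\eta\}$ meets the neck in two annuli. On each of them, the gradient of the error term in \eqref{eq:planes} tends to zero, again by \eqref{eq:neck} and \eqref{eq:Theta}. After rescaling domain and target by $\eta^{-1}$, the map $X$ thus converges in $C^1$ on each annulus to an injective linear map. So $X$ is injective on each annulus for small $t$. One of the points $P,P'$ must then lie in $S_\ell$ and the other in $S_0$, and this contradicts Lemma~\ref{lem:separate}.
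\end{proof}

Theorems~\ref{thm:immersion}, \ref{thm:area} and~\ref{thm:embedded} together prove the theorem stated in the introduction.

\end{document}
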